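\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\title[Non-negative ground states]{Non-negative ground states of Levin--Wen models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 81V27, 18M20, Secondary: 57R56, 81P40}
\keywords{Intrinsic sign problem, Levin--Wen model, Double semion, Pentagon equation}

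\begin{document}

\begin{abstract}
The Levin--Wen models whose ground states can be made entrywise non-negative by a unitary circuit of bounded depth are determined. They are exactly the models whose anyons are those of an untwisted gauge theory with a finite gauge group. In particular, the signs of the double semion ground state cannot be removed, as conjectured by Freedman. First, copies of a non-negative state are glued into $3$-manifolds, and it is shown that the effect of the circuit can be suppressed using non-negative operators only. Next, a limit of this construction yields positive bases for the Turaev--Viro theory. Then the gauge group is found by comparing two dual multiplications, a step that resembles part of the classification of finite bijective solutions to the Pentagon Equation by Colazzo, Okni\'nski and Van Antwerpen. No translation invariance is assumed, and positivity is needed only for the reduced density matrix of one large disc.
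\end{abstract}

\maketitle

\section{Introduction}

A vector in $(\mathbb C^q)^{\otimes N}$, or a matrix acting on this space, is called \emph{non-negative} if all its entries in the standard product basis are non-negative real numbers. Suppose that the tensor factors are indexed by the triangles of a triangulated closed oriented surface, which we call \emph{sites}. A \emph{circuit of depth $k$} is a product of $k$ layers, where a layer is a product of unitary gates with disjoint supports and each gate acts on one site or on two adjacent sites. A unitary fusion category $\A$, whose $6j$-symbols solve the pentagon equation, determines a gapped Hamiltonian on such a surface, the \emph{Levin--Wen model} \cite{LW}. Its anyons form the Drinfeld centre $\ZZ(\A)$. The ground state is said to have an \emph{intrinsic sign problem} if it cannot be made non-negative by circuits for which $k$ and $q$ stay bounded as the lattice grows.

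This notion comes from quantum Monte Carlo simulation. A Hamiltonian with non-positive off-diagonal entries, called \emph{stoquastic}, always has a non-negative ground state. Fisher asked whether a gapped ground state can have an intrinsic sign problem, and Freedman conjectured that the double semion model is an example; both are recorded in the introduction of \cite{Ha}. In that paper Hastings proved a weaker statement: the double semion phase contains no stoquastic Hamiltonian that is a sum of commuting projectors and satisfies the condition TQO-2. He also conjectured that every such Hamiltonian is in the phase of a discrete gauge theory. Further obstructions to stoquastic Hamiltonians were later derived by field-theoretic arguments. Smith, Golan and Ringel \cite{SGR} found a condition on the topological spins. Seo, You, Kim and Cho \cite{SYKC} found that all higher Gauss sums must be positive. Their test decides all but four of the $405$ topological orders they examine, and the doubled Fibonacci and doubled Ising orders are among the four left open.

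Here we prove Freedman's conjecture, and we settle the corresponding question for every Levin--Wen model. By a \emph{hexagon of side $L$} we mean a disc triangulated like a regular hexagon with $6L^2$ triangles in the triangular lattice. Our main result is the following.

\begin{thm}\label{main}
For a unitary fusion category $\A$ the following are equivalent.
\begin{enumerate}
\item There exist $k$ and $q$ with this property: for arbitrarily large $L$ there are a surface containing a hexagon of side $L$, a ground state $\Psi$ of the Levin--Wen model of $\A$ on it, and a circuit $U$ of depth $k$ on sites of dimension $q$, such that $U\Psi$ is non-negative.
\item The same holds with the weaker requirement that the reduced density matrix of $U\Psi$ on the hexagon is non-negative.
\item $\ZZ(\A)$ is braided equivalent to $\ZZ(\Vect_G)$ for some finite group $G$.
\end{enumerate}
\end{thm}

The substance of the theorem is the implication (2)$\Rightarrow$(3). It concerns a single state, so it makes no assumption on a Hamiltonian for $U\Psi$. The implication (3)$\Rightarrow$(1) follows from known results.

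One step of the proof has a parallel in the work of Colazzo, Okni\'nski and Van Antwerpen \cite{COV} on finite bijective solutions to the Pentagon Equation, which are the same as its solutions in non-negative unitary matrices. Such a solution carries two multiplications, one from the solution and one from its inverse. Each splits the underlying set into idempotents and a group. After a retraction, the idempotents of either multiplication form the group of the other \cite[Theorem 2.4 and Lemma 5.1]{COV}. A similar relation appears between the two multiplications on the state space of the torus. The main contribution of the paper is the passage from one lattice state to a setting in which this relation holds.

The proof has four steps. In Section~\ref{sec:sums} we place a copy of the ground state on each tetrahedron of a triangulated $3$-manifold and contract along the faces. Such contractions were related to Turaev--Viro invariants by Sheffer, Stern and Berg \cite{SSB} for lens spaces, and by Del Zotto, Gadde and Putrov \cite{DGP} in general. They are not invariant under circuits. A circuit leaves a defect along every edge of the triangulation, and these defects are the source of spurious contributions to entanglement invariants \cite{ZH,GL}. Proposition~\ref{pro:bound} bounds their effect.

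Section~\ref{sec:cut} contains the central step. A defect can be cut by undoing the circuit on a small disc, but the operator that does this is not non-negative. We construct a mixture of non-negative operators that has the same effect as a mixture containing the cut with positive weight. A coupling argument of Doeblin type then shows that the contractions converge to the Turaev--Viro invariant, up to local factors (Theorem~\ref{thm:limit}).

In Section~\ref{sec:bases} we allow boundaries and obtain bases of the state spaces in which every bordism is non-negative up to a scalar (Theorem~\ref{thm:basis}). Section~\ref{sec:groups} is the algebraic step that produces the group. Theorem~\ref{main} is deduced in Section~\ref{sec:main}, and Section~\ref{sec:remarks} contains examples and discusses the limits of the result.

\section{Levin--Wen states and state sums}\label{sec:sums}

In this section we glue ground states into closed $3$-manifolds and estimate the effect of operators inserted along the edges.

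Let $d_a$ be the dimensions of the simple objects of $\A$, and let $D=\sum_a d_a^2$. We write $Z(M)$ for the Turaev--Viro invariant, so that $Z(S^3)=1/D$. Triangulations need not be simplicial. A \emph{disc} in a surface is an embedded closed disc that is a union of sites.

The model attaches to a site the space $\bigoplus_{a,b,c}\Hom(1,a\otimes b\otimes c)$, where $a,b,c$ label its sides. We embed this space in $\mathbb C^q$; enlarging $q$ amounts to adding ancillas in a product state. On a triangulated sphere $\Delta$ the ground state $\Omega_\Delta$ is unique up to a scalar. Its amplitude is zero unless adjacent labels match. Otherwise it is the evaluation of the dual graph, multiplied by $d_a^{1/2}$ for each edge with label $a$ and by $D^{-1/2}$ for each vertex. With this normalization $\|\Omega_\Delta\|^2=1/D$. We use the following standard facts, see \cite{BK,Ki,KRV,QW}.
\begin{itemize}
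\item[(F1)] The reduced density matrix of a normalized ground state on a disc depends only on the triangulated disc, and not on the surface or the ground state.
\item[(F2)] For two triangulations of a disc that agree on the boundary, there is a partial isometry between their Hilbert spaces that maps $\Omega_\Delta$ to $\Omega_{\Delta'}$ whenever $\Delta'$ arises from $\Delta$ by replacing the first with the second.
\item[(F3)] If $M$ is decomposed into polytopes, then $Z(M)$ is obtained by contracting the evaluations of the $3$-cells along the $2$-cells and summing over labels, with weight $d_a$ for each edge and $D^{-1}$ for each vertex. For a manifold bounded by spheres, the state sum lies in the tensor product of the one-dimensional ground state spaces of these spheres.
\end{itemize}

Until the end of Section~\ref{sec:bases} we fix $k\geq1$ and $q$. For every large $L$ we are given a triangulated sphere $\Delta$ containing a hexagon of side $3L$, and a circuit $U$ of depth $k$ on it. We put $\Omega=\Omega_\Delta$. A quantity is \emph{bounded} if it has a bound independent of $L$, and $x\lesssim y$ means that $x$ is at most a bounded multiple of $y$. Bounds may depend on $\A,k,q$ and on the triangulated $3$-manifolds under consideration.

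Draw the concentric hexagon of side $L$ and three of its radii at angles of $120^\circ$. This divides $\Delta$ like the boundary of a tetrahedron. There are four \emph{faces} (three rhombi and the outer face), six paths between them, called \emph{seams}, and four \emph{corners}. We give the centre the colour $0$ and the other corners the colours $1,2,3$.

\begin{defn}
A triangulation of an oriented $3$-manifold $M$ is \emph{coloured} if its vertices are coloured by $0,1,2,3$ so that each tetrahedron has all four colours. The colours identify the boundary of each tetrahedron $t$ with $\Delta$. We call $t$ \emph{positive} if this identification preserves orientation, and \emph{negative} otherwise.
\end{defn}

Adjacent tetrahedra have opposite signs. Hence an interior edge lies in an even number of tetrahedra, called its \emph{degree}. Suppose that $M$ is closed and that a vector $\xi_t$ in the Hilbert space of $\Delta$ is given for every $t$. Place $\xi_t$ on the positive tetrahedra and $\overline{\xi_t}$ on the negative ones, and contract along all faces. We denote the resulting number by $\langle \xi_t\rangle_M$.

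Define an operator $R_t$ as follows. An edge of $\Delta$ with label $a$ that lies in $p$ tetrahedra of $M$ contributes the factor $d_a^{1/p-1/2}$. A vertex of $\Delta$ that lies in $p$ tetrahedra contributes $D^{1/2-1/p}$. Off the seams we have $p=2$, and these factors equal $1$. We regard each remaining factor as an invertible one-site gate on an adjacent site. Around each edge and vertex the weights now multiply to those in (F3), so
\[
\langle R_t\Omega\rangle_M=Z(M).
\]

\begin{defn}
Let $\sigma$ be an edge or a vertex of $M$. A \emph{defect} at $\sigma$ consists of a disc $X_t\subset\Delta$ and an operator $O_t$ on $X_t$ for every $t\supset\sigma$. The discs must agree on the common faces that contain $\sigma$. If $\sigma$ is an edge, then $X_t$ meets the seams in one arc of the seam $\sigma$, which cuts it into two discs. If $\sigma$ is a vertex, then $X_t$ meets the seams in three arcs starting at the corner $\sigma$, which cut it into three discs.
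\end{defn}

\begin{lem}\label{lem:local}
To each defect $O$ one can attach a number $[O]$ such that inserting pairwise disjoint defects $O^1,\dots,O^s$ gives
\[
\Bigl\langle \prod_i O^i_t\,R_t\Omega\Bigr\rangle_M=Z(M)\prod_i[O^i].
\]
Here $O^i_t=\id$ if $t$ does not take part in $O^i$. The number $[O]$ depends only on the defect and on the tetrahedra around $\sigma$. It is linear in $O_t$ for positive $t$ and antilinear for negative $t$.
\end{lem}

\begin{proof}
In each $t\supset\sigma$, span $\partial X_t$ by a new $2$-cell. This splits off a $3$-cell bounded by $X_t$ and the new $2$-cell, and the evaluation of $t$ is the contraction of the evaluations of the two parts. The cells split off for one defect fit together like the tetrahedra around $\sigma$, so they form a ball. The balls of different defects are disjoint.

Contracting everything inside one ball gives a linear functional on the Hilbert space of its boundary sphere. If all $O_t$ are the identity, this functional is the state sum of the ball. What remains is the state sum of the complement of the balls, which by (F3) is a multiple of the product of the ground states of the boundary spheres. So we may define $[O]$ as the ratio of the values of the two functionals on the ground state.
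\end{proof}

We mostly use defects at edges with the same operator $O$ in every tetrahedron. An operator near a seam is \emph{one-sided} if it is a tensor product of operators on the two sides of the seam. A vector in a tensor product of two spaces is regarded as a matrix, and $\|\cdot\|_p$ is its Schatten norm.

\begin{lem}\label{lem:norm}
Let $O$ be such a defect, on a disc $X$ at an edge of degree $2m$. Let $\Delta'$ be any triangulated sphere containing $X$, divided into two discs by a circle that meets $X$ in the arc of the seam. Let $R$ be the product of the factors above along this circle, with $p=2m$. Then
\begin{equation}\label{eq:schatten}
[O]=D\,\|OR\,\Omega_{\Delta'}\|_{2m}^{2m}.
\end{equation}
Moreover:
\begin{enumerate}
\item $[O]\geq0$, and $[O]>0$ if $O$ is invertible;
\item $[VO'O'']=[O'][O'']$ if $V$ is a one-sided unitary and $O',O''$ are disjoint defects inside $X$;
\item $[KO]\lesssim\|K\|^{2m}[O]$ if $K$ acts on a bounded number of sites of $X$.
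\end{enumerate}
\end{lem}

\begin{proof}
Glue $2m$ balls with boundary $\Delta'$ cyclically, using the two discs alternately. The result is $S^3$, and the contraction is $\Tr(xx^*)^m$ for $x=OR\Omega_{\Delta'}$. The proof of Lemma~\ref{lem:local} applies to this decomposition and gives \eqref{eq:schatten}, (1) and (2). For (3), write $K$ as a sum of a bounded number of one-sided operators of norm at most $\|K\|$, and use the triangle inequality.
\end{proof}

Put $r=100k$. The \emph{ball of radius $\rho$} about a vertex of $\Delta$ is the hexagon of side $\rho$ centred there. The \emph{strip} of a seam is the union of the balls of radius $3r$ about those of its vertices that are at distance at least $50r$ from the corners. The six strips are disjoint discs. The \emph{corner discs} are the balls of radius $102r$ about the corners. They overlap the strips, so Lemma~\ref{lem:local} does not apply to operators placed on both. The next estimate replaces it.

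\begin{pro}\label{pro:bound}
For each edge $e$ of $M$ let $O_e$ be an operator on the strip of $e$, and for each $t$ let $Y_t$ be an operator on the union of the corner discs. Then
\[
\Bigl|\Bigl\langle Y_t\prod_{e\subset t}O_e\,R_t\Omega\Bigr\rangle_M\Bigr|\lesssim\prod_t\|Y_t\|\prod_e[O_e],
\]
with a constant independent of the operators.
\end{pro}

\begin{proof}
Removing the strips and the corner discs from a face leaves a disc. Its boundary consists of three long arcs along strips and three arcs of bounded length. No operator acts on this disc, so by (F2) we may retriangulate it without changing the contraction. Join the ends of each long arc by a single edge, triangulate the three resulting caps arbitrarily, and triangulate the middle polygon without new vertices. The strip of $e$ and its two caps form a disc $E_e$ of bounded perimeter. The six discs $E_e$ are disjoint, and a bounded number of sites lies outside them.

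Replace each $E_e$ by a disc $E_e^0$ with the same boundary and a bounded number of sites. This gives a sphere $\Delta^0$ from a finite list. Let $\iota_e$ be the partial isometry from $E_e^0$ to $E_e$ given by (F2), and let $\mathcal V_e$ be the support of the reduced density matrix on $E_e^0$. Let $R_e$ be the part of $R_t$ on the strip of $e$, and $R_t'$ the part outside the strips. With $x_e=O_eR_e\iota_e$, the vector on $t$ is
\[
Y_tR_t'\Bigl(\bigotimes_{e\subset t}x_e\Bigr)\Omega_{\Delta^0}.
\]
If $e$ has degree $2m_e$, let $\nu_e$ be the maximum of $\|x_e\eta\|_{2m_e}$ over unit vectors $\eta\in\mathcal V_e$.

Expand $\Omega_{\Delta^0}$ in orthonormal bases of the spaces $\mathcal V_e$ and of the remaining sites, and expand $Y_tR_t'$ in products of one-site matrix units. The contraction becomes a sum of a bounded number of terms, with coefficients of modulus $\lesssim\prod_t\|Y_t\|$. Each term is a product over the edges $e$ of traces of products of $2m_e$ matrices. Each of these matrices, or its adjoint, arises from some $x_e\eta$ by applying a one-sided operator of norm at most $1$. By H\"older's inequality the trace has modulus at most $\nu_e^{2m_e}$.

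It remains to show that $\nu_e^{2m_e}\lesssim[O_e]$. Close up $E_e$ to a sphere by a disc $E'$ of bounded size, and continue the seam through $E'$ to a circle. By \eqref{eq:schatten},
\[
[O_e]=D\,\|(x_e\otimes\id)\zeta\|_{2m_e}^{2m_e},\qquad \zeta=R''\Omega_{E_e^0\cup E'},
\]
where $R''$ is an invertible operator on $E'$. By (F1), the support of $\zeta$ on $E_e^0$ is $\mathcal V_e$. So every unit vector $\eta\in\mathcal V_e$ equals $(\id\otimes f)\zeta$ for a functional $f$ on the Hilbert space of $E'$. Only finitely many $\zeta$ occur, so $f$ can be taken bounded. Writing $f$ as a bounded sum of one-sided functionals gives $\|x_e\eta\|_{2m_e}\lesssim\|(x_e\otimes\id)\zeta\|_{2m_e}$.
\end{proof}

\section{Cutting a circuit with non-negative operators}\label{sec:cut}

We now recover $Z(M)$ from copies of $U\Omega$, using only non-negative operators along the edges. In this section $M$ is closed and coloured, and $U\Omega$ need not be non-negative.

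Write $U\Omega=(UR_t^{-1})R_t\Omega$, and regard $UR_t^{-1}$ as a circuit of depth $k+1$ with invertible gates. Deleting all of its gates that meet a ball $P$ of bounded radius amounts to multiplying it on the left by an operator $C$, the \emph{cut} at $P$. Cancelling gates layer by layer shows that $C$ is supported within distance $k+2$ of $P$. It also shows that $C$ and $C^{-1}$ are bounded, and that cuts at distant balls can be made independently.

On a straight segment of each seam mark $3n$ vertices, at distance at least $10r$ from each other and at least $200r$ from the ends of the segment. We choose $n$ so that $n\to\infty$ as $L\to\infty$. The balls of radius $2r$ about the marked vertices are called \emph{patches}. For an edge $e$, let $C_{e,i}$ be the cut at the ball of radius $r$ about the $i$-th marked vertex. It acts on the $i$-th patch and depends only on the seam and the degree of $e$. For a vertex $v$ of $t$, let $C_{v,t}$ be the cut at the ball of radius $100r$ about the corresponding corner. The family $C_v=(C_{v,t})_t$ depends only on the star of $v$.

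Let $\kappa_{e,i}$ be arbitrary operators on the patches, and let $Y_{v,t}$ be operators on the balls of radius $101r$ about the corners. Put
\[
\langle\kappa,Y\rangle_M=\Bigl\langle\prod_{v\in t}Y_{v,t}\prod_{e\subset t}\prod_{i=1}^{3n}\kappa_{e,i}\;U\Omega\Bigr\rangle_M.
\]

\begin{lem}\label{lem:cut}
There are invertible operators $U_e$ on the strips, depending only on the seam and the degree of $e$, such that $O_e(\kappa_e)=\kappa_{e,1}\cdots\kappa_{e,3n}U_e$ has the following properties.
\begin{enumerate}
\item We have
\[
\langle\kappa,Y\rangle_M=\Bigl\langle\prod_{v\in t}\widetilde Y_{v,t}\prod_{e\subset t}O_e(\kappa_e)\,R_t\Omega\Bigr\rangle_M,
\]
where $\widetilde Y_{v,t}=V^{-1}Y_{v,t}C_{v,t}^{-1}V$ acts on a corner disc and $V$ is a unitary independent of $M$ and $t$.
\item If $\kappa_{e,i}=C_{e,i}$, then $O_e(\kappa_e)=V'O'O''$. Here $V'$ is a one-sided unitary near the $i$-th patch, and $O',O''$ act on disjoint discs before and after the $i$-th marked vertex. The operator $O'$ involves only the $\kappa_{e,j}$ with $j<i$, and $O''$ only those with $j>i$.
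\end{enumerate}
\end{lem}

\begin{proof}
Cut $UR_t^{-1}$ at the four corners. Call a remaining gate \emph{essential} if it meets a patch or a site touching a seam, or if it precedes such a gate in the causal order of the circuit. The essential gates lie in the strips. Let $U_e$ be the product of those in the strip of $e$. The other gates can be moved to the end of the circuit. They form a circuit $V$ that does not depend on $t$, avoids the patches, and is a tensor product of unitaries on the four faces. Such a unitary cancels in the contraction. This proves (1).

For (2), note that $C_{e,i}U_e$ is $U_e$ with the gates meeting a ball of radius $r$ deleted. Take a straight row of sites that crosses the strip at the marked vertex. Consider the remaining gates that meet this row or follow such a gate. They lie within distance $k+2$ of the row and outside the ball. Hence they avoid the seam and the other patches, and can be moved to the end to form $V'$. Every other gate lies on one side of the row.
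\end{proof}

The cuts are complex operators. We next simulate them by non-negative ones. Add to every site an ancilla qubit in the state $|0\rangle$, on which $U$ acts trivially. Fix a patch on an edge of degree $2m$, with cut $C$, and choose two ancillas in it on opposite sides of the seam. Let $y=(|0\rangle+\sqrt{-1}\,|1\rangle)/\sqrt2$ and
\[
\widehat C=C\otimes|y\,y\rangle\langle00|+\overline C\otimes|\bar y\,\bar y\rangle\langle00|,
\]
where bars denote entrywise conjugation. This is a real matrix. Let $J$ be the matrix on the patch whose entries all equal $2m\|\widehat C\|$. Then
\[
K_j=J+j\widehat C\qquad(0\leq j\leq 2m)
\]
are bounded non-negative matrices. Define
\begin{equation}\label{eq:N}
N(M;Y)=\sum_\kappa c(\kappa)\,\langle\kappa,Y\rangle_M .
\end{equation}
In this sum each $\kappa_{e,i}$ runs independently through the matrices $K_j$ with $j$ even, the matrix $K_j$ has weight $\binom{2m}{j}$, and $c(\kappa)$ is the product of the weights.

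\begin{lem}\label{lem:difference}
The sum \eqref{eq:N} is unchanged if each $\kappa_{e,i}$ runs instead through $C$ and $\overline C$, each with weight $(2m)!$, and the matrices $K_j$ with $j$ odd, with weight $\binom{2m}{j}$.
\end{lem}

\begin{proof}
We treat one patch at a time. For real $s$, let $p(s)$ be the contraction with $J+s\widehat C$ on this patch in all $2m$ tetrahedra. This is a polynomial of degree at most $2m$. Its coefficient $p_{2m}$ of $s^{2m}$ is the contraction with $\widehat C$. The $2m$-th finite difference gives
\[
\sum_{j\text{ even}}\binom{2m}{j}p(j)=(2m)!\,p_{2m}+\sum_{j\text{ odd}}\binom{2m}{j}p(j).
\]
Consecutive tetrahedra around the edge share a face containing one of the two ancillas, and $y\perp\bar y$. So only two terms survive in $p_{2m}$: the one with $C$ in every tetrahedron and the one with $\overline C$ in every tetrahedron.
\end{proof}

For the rest of this section we use the second form of the sum. For a sequence $\kappa_e=(\kappa_{e,i})_i$ put
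\[
w_e(\kappa_e)=[O_e(\kappa_e)],\qquad a_e=\sum_{\kappa_e}c(\kappa_e)w_e(\kappa_e),\qquad \pi_e(\kappa_e)=\frac{c(\kappa_e)w_e(\kappa_e)}{a_e}.
\]
By Lemma~\ref{lem:norm}(1) all weights are non-negative, and the sequence consisting only of cuts has positive weight. So $a_e>0$ and $\pi_e$ is a probability distribution. For given $L$, both depend only on the seam and the degree of $e$. We divide the $3n$ positions into three consecutive \emph{thirds}.

\begin{lem}\label{lem:mix}
As $L\to\infty$, the $\pi_e$-probability that both outer thirds contain a cut tends to $1$. Moreover, the total variation distance between the joint law of the outer thirds and the product of their laws tends to $0$.
\end{lem}

\begin{proof}
Replacing the cut $C$ at position $i$ by another option $K$ multiplies $O_e(\kappa_e)$ on the left by $KC^{-1}$. By Lemma~\ref{lem:norm}(3), this increases $w_e$ by at most a bounded factor. Hence there is $\delta>0$, independent of $L$, such that a given position carries the cut with probability at least $\delta$, conditionally on all other positions. So a given third has no cut with probability at most $(1-\delta)^n$.

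Now take independent samples $\kappa,\kappa'$. With probability at least $1-(1-\delta^2)^n$ they have a cut at a common position in the middle third. In that case exchange their tails after the first such position, and otherwise do nothing. This is an involution. By Lemmas~\ref{lem:cut}(2) and~\ref{lem:norm}(2), the weight $w_e$ factorizes at a cut, so the involution preserves $\pi_e\otimes\pi_e$. When the exchange takes place, the new first sample has the first third of $\kappa$ and the last third of $\kappa'$. These two are independent, so the distance is at most $(1-\delta^2)^n$.
\end{proof}

We can now show that only local factors survive in the limit.

\begin{thm}\label{thm:limit}
For each vertex $v$ there is a function $\lambda_v$ of $Y_v=(Y_{v,t})_t$ such that, uniformly for bounded $Y$,
\[
\frac{N(M;Y)}{\prod_ea_e}=Z(M)\prod_v\lambda_v(Y_v)+o(1)\qquad(L\to\infty).
\]
It is linear in $Y_{v,t}$ for positive $t$, antilinear for negative $t$, and has bounded coefficients. It depends only on $L$ and the oriented coloured star of $v$, and is conjugated when the orientation is reversed. Finally, $\lambda_v(C_v)\to1$.
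\end{thm}

\begin{proof}
By Lemma~\ref{lem:cut}(1) and Proposition~\ref{pro:bound},
\begin{equation}\label{eq:dominate}
|\langle\kappa,Y\rangle_M|\lesssim\prod_ew_e(\kappa_e).
\end{equation}
So configurations of probability zero contribute nothing to $N(M;Y)$. By Lemma~\ref{lem:difference}, the left side in the statement is the expectation, under $\bigotimes_e\pi_e$, of the bounded function
\[
F(\kappa)=\langle\kappa,Y\rangle_M\Big/\prod_ew_e(\kappa_e).
\]

Suppose that every outer third contains a cut. On each edge, apply Lemma~\ref{lem:cut}(2) at the cut nearest to each end. The one-sided unitaries cancel, and $O_e(\kappa_e)$ splits into a middle piece and two end pieces. Write $O_{e,v}$ for the end piece at $v$. The operators $\widetilde Y_{v,t}$ and the end pieces at $v$ together form a defect $O_v$ at $v$. These defects and the middle pieces are pairwise disjoint. By Lemmas~\ref{lem:local} and~\ref{lem:norm}(2), the middle pieces cancel in $F$, and
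\begin{equation}\label{eq:F}
F(\kappa)=Z(M)\prod_vf_v,\qquad f_v=[O_v]\Big/\prod_{e\ni v}[O_{e,v}].
\end{equation}
The number $f_v$ depends only on the star of $v$, on $Y_v$ and on the thirds adjacent to $v$. We put $f_v=0$ if one of these thirds has no cut or if the denominator vanishes.

If $Y_v=C_v$, then $\widetilde Y_{v,t}=\id$ and $O_v$ is the disjoint union of the end pieces. So the quotient $f_v$ equals $1$, as one sees by applying Lemma~\ref{lem:local} in the double of the star of $v$, which is a coloured $3$-sphere. For general $Y_v$, apply \eqref{eq:dominate} and \eqref{eq:F} to this sphere, with cuts at all other vertices and on all patches outside $O_v$. Since $Z(S^3)\neq0$, we find that $f_v$ is bounded.

Let $\lambda_v(Y_v)$ be the expectation of $f_v$. By Lemma~\ref{lem:mix}, equality \eqref{eq:F} holds with probability $1-o(1)$, and the outer thirds of all edges are independent up to $o(1)$ in total variation. Different $f_v$ depend on different thirds, and all functions involved are bounded. The formula follows, and so do the stated properties of $\lambda_v$.
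\end{proof}

\section{From non-negative states to positive bases}\label{sec:bases}

In this section we apply Theorem~\ref{thm:limit} to manifolds glued from pieces with boundary. The category $\CC=\ZZ(\A)$ is unitary and modular, has dimension $D^2$, and has no anomaly. Its Reshetikhin--Turaev theory is therefore a unitary topological field theory on oriented manifolds \cite{Tu}. On closed manifolds it equals the Turaev--Viro invariant of $\A$ \cite{TV}, so we denote it by $Z$ as well.

Fix a closed oriented surface $\Sigma_g$ of each genus $g$. A \emph{bordism} is a compact connected oriented $3$-manifold $M$ each of whose boundary components is identified with some $\Sigma_g$ or $-\Sigma_g$. Then $Z(M)$ is a tensor with one factor $Z(\Sigma_g)$ or $\overline{Z(\Sigma_g)}$ for each boundary component. We have $Z(-M)=\overline{Z(M)}$, and gluing corresponds to contraction.

\begin{defn}
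A \emph{positive basis} of $Z$ is a choice of an orthonormal basis in each $Z(\Sigma_g)$ such that, for every bordism $M$, the tensor $Z(M)$ is a complex multiple of a tensor with non-negative coordinates.
\end{defn}

We need a standard consequence of invariant theory.

\begin{lem}\label{lem:weyl}
For each $g$ let $V_g$ be a Hilbert space of the same dimension as $Z(\Sigma_g)$. Let $T(M)$ be tensors over these spaces, of the same types as $Z(M)$, with $T(-M)=\overline{T(M)}$. Suppose that every complete contraction of the tensors $T(M)$ equals the corresponding contraction of the tensors $Z(M)$. Then there are unitaries $V_g\to Z(\Sigma_g)$ that map every $T(M)$ to $Z(M)$.
\end{lem}

\begin{proof}
Identify $V_g$ with $Z(\Sigma_g)$, and first consider finitely many bordisms. By the first fundamental theorem of invariant theory, the polynomials in a family of tensors and their conjugates that are invariant under $\prod_gU(V_g)$ are spanned by complete contractions. Invariant polynomials separate the orbits of a compact group. This settles the finite case, and the general case follows from the compactness of $\prod_gU(V_g)$.
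\end{proof}

Fix triangulations of $\Sigma_g$ and of a collar $\Sigma_g\times[0,1]$. Triangulate each bordism so that it contains these collars, using the same triangulation for $M$ and $-M$. Take the barycentric subdivision and colour each vertex by the dimension of its simplex. Boundary triangles then have the colours $0,1,2$. After any gluing, a vertex or an edge of $\Sigma_g$ has the same star, and this star is symmetric under reflection in $\Sigma_g$. We use it to define the degrees of boundary edges, and hence $a_e$ and $\lambda_v$ on the boundary.

For a bordism $M$ define $N(M;Y)$ by \eqref{eq:N}, in its original form with even $j$, and with two changes. The sites of the boundary faces are not contracted. The indices $j$ on the patches of boundary edges are not summed, and carry the weight $\binom{2m}{j}^{1/2}$. Thus $N(M;Y)$ is a tensor with one coordinate space $\mathcal H_g$ for each boundary component of genus $g$, and gluing corresponds to contraction.

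\begin{lem}\label{lem:corner}
For large $L$ one can choose all $Y_{v,t}$ to be matrix units in such a way that $|\lambda_v(Y_v)|$ is bounded away from $0$. For a vertex of $\Sigma_g$ the choice can be made independent of $M$ and symmetric under reflection, with $\lambda_v(Y_v)>0$.
\end{lem}

\begin{proof}
Each $C_{v,t}$ is a combination of a bounded number of matrix units with bounded coefficients, and $\lambda_v(C_v)\to1$. For an interior vertex the claim follows by multilinearity.

Let $v$ be a vertex of $\Sigma_g$. For tuples $Y,Y'$ of matrix units on one half of its star, let $\beta(Y',Y)$ be the value of $\lambda_v$ with $Y$ on this half and $Y'$ on its mirror image. Apply Theorem~\ref{thm:limit} to the double of a handlebody $H$ bounded by $\Sigma_g$, with cuts at all other vertices. The invariant of the double is $\|Z(H)\|^2>0$. So, up to $o(1)$, the matrix $\beta$ is a positive multiple of the Gram matrix of the vectors $N(H;Y)$. It has bounded size, and its quadratic form tends to $1$ on the bounded vector given by the cuts. Hence some diagonal entry has real part bounded below by a positive constant. This entry is real, because reflection reverses the orientation of the star.
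\end{proof}

We come to the main result of this section.

\begin{thm}\label{thm:basis}
Suppose that, for all large $L$, the reduced density matrix $\rho$ of $U\Omega$ on the concentric hexagon of side $2L$ is non-negative. Then $Z$ has a positive basis.
\end{thm}

\begin{proof}
The ancillas added in Section~\ref{sec:cut} keep $\rho$ non-negative. Choose $Y$ as in Lemma~\ref{lem:corner}, in the same way for $M$ and $-M$. All inserted operators are non-negative and act inside the hexagon of side $2L$. The sites outside this hexagon belong to the outer face. That face has the colours $1,2,3$, so it never lies in $\partial M$. Contracting these sites first replaces each pair of tetrahedra with a common outer face by a positive multiple of $\rho$. Hence $N(M;Y)$ is non-negative.

Divide $N(M;Y)$ by $a_e$ and $\lambda_v(Y_v)$ for all interior edges and vertices, and by their square roots for all boundary edges and vertices. Call the result $T_L(M)$. It is a complex multiple of a non-negative tensor, and $T_L(-M)=\overline{T_L(M)}$. By Theorem~\ref{thm:limit} and Lemma~\ref{lem:corner}, every complete contraction of these tensors converges to the invariant $Z$ of the glued manifold. In particular, their norms are bounded.

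Consider the matrix $P_L=T_L(\Sigma_g\times[0,1])$ on $\mathcal H_g$. The trace of every non-empty word in $P_L$ and $P_L^*$ converges to $n_g=Z(\Sigma_g\times S^1)=\dim Z(\Sigma_g)$. Therefore
\[
\|P_L-P_L^*\|_2\to0,\qquad\|P_L^2-P_L\|_2\to0,\qquad\|P_L\|_2^2\to n_g.
\]
Since $\Tr P_L\to n_g>0$, the common phase of the entries of $P_L$ tends to $1$. So, up to $o(1)$ in the norm $\|\cdot\|_2$, the matrix $P_L$ equals a symmetric non-negative matrix. Rounding the eigenvalues of that matrix shows that $P_L$ also equals, up to $o(1)$, a real orthogonal projection $\Pi_L$ of rank $n_g$.

Fix a free ultrafilter on the values of $L$. The ultraproduct of the real coordinate spaces underlying $\mathcal H_g$ is a Hilbert lattice. On it the $\Pi_L$ define an orthogonal projection $\Pi$ of rank $n_g$ that preserves positivity. If $x=\Pi x$, then $|x|\leq\Pi|x|$, and comparing norms gives $|x|=\Pi|x|$. So the range of $\Pi$ is a finite-dimensional sublattice. Such a sublattice has a basis of pairwise disjoint positive unit vectors \cite[Chapter II]{Sc}, and disjoint vectors are orthogonal. Thus there are non-negative vectors $b_{1,L},\dots,b_{n_g,L}\in\mathcal H_g$ such that, along the ultrafilter,
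\begin{equation}\label{eq:resolution}
\Bigl\|P_L-\sum_ib_{i,L}b_{i,L}^*\Bigr\|_2\to0.
\end{equation}

Let $T(M)$ be the tensor over the spaces $\mathbb C^{n_g}$ whose coordinates are the limits of $\langle b_{i_1,L}\otimes\dots\otimes b_{i_s,L},T_L(M)\rangle$. It is a complex multiple of a non-negative tensor. A complete contraction of the $T(M)$ is the limit of the same contraction of the $T_L(M)$, with $\sum_ib_{i,L}b_{i,L}^*$ inserted at each gluing. In this network no tensor is contracted with itself, so its modulus is at most the product of the Hilbert space norms of its tensors. By \eqref{eq:resolution} we may therefore replace each inserted matrix by $P_L$. The limit is then the invariant $Z$ of the glued manifold. Now apply Lemma~\ref{lem:weyl}.
\end{proof}

\section{From positive bases to finite groups}\label{sec:groups}

Throughout this section $Z$ has a positive basis. A non-negative unitary matrix is a permutation matrix, so each mapping class acts by a permutation times a phase; compare \cite{SGR}. Hence $Z(\Sigma)$ has a distinguished basis for every connected surface $\Sigma$, well defined up to a common phase. The words \emph{diagonal} and \emph{support} refer to this basis. For a handlebody $H$, let $F(H)$ be the span of the support of $Z(H)$.

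If $H$ is embedded in $\Sigma\times(0,1)$ and $v\in Z(\partial H)$, let $\Lambda(v)$ be the operator on $Z(\Sigma)$ obtained by removing $H$ and inserting $v$. The first lemma uses the decomposition of the unit in a positive basis, an idea of Lu, Yan and Zhu \cite{LYZ}.

\begin{lem}\label{lem:diagonal}
Choose the phase of the basis of $Z(\partial H)$ so that $Z(H)$ is non-negative. Then $\Lambda(v)$ is non-negative if $v$ is non-negative, and $\Lambda(v)$ is diagonal if $v\in F(H)$.
\end{lem}

\begin{proof}
For basis vectors $b$, the matrices $\Lambda(b)$ are non-negative up to one common phase. If $Z(H)=\sum_bc_bb$, then $\sum_bc_b\Lambda(b)=\id$. So the phase is $1$, and $\Lambda(b)$ is diagonal whenever $c_b>0$.
\end{proof}

We recall some facts on ribbon graphs \cite{Tu}. Let $\alpha_1,\dots,\alpha_g$ be meridians of $H$ whose discs cut it into a ball. Then
\begin{equation}\label{eq:skein}
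Z(\partial H)=\bigoplus_{a_1,\dots,a_g}\Hom_\CC(1,a_1\otimes a_1^*\otimes\dots\otimes a_g\otimes a_g^*),
\end{equation}
where the $a_i$ run through the simple objects of $\CC$. The summands are orthogonal. Each is spanned by graphs that cross the $i$-th disc once, with colour $a_i$. In genus one this gives the fusion algebra $K$, with orthonormal basis $[a]$ and character $d([a])=d_a$. For a simple curve $\gamma$ on a surface and $v\in K$, we write $\Lambda_\gamma(v)$ for the operator defined by a solid torus around $\gamma$, with the framing of the surface.

For a fusion subcategory $\E\subseteq\CC$, let $\E'$ be its centralizer and let $\omega_\E=(\dim\E)^{-1}\sum_{a\in\E}d_a[a]$. Every $\Lambda_{\alpha_i}(v)$ acts by a scalar on each summand of \eqref{eq:skein}. By \cite{Mu}, the operator $\Lambda_{\alpha_i}(\omega_\E)$ is the projection onto the summands with $a_i\in\E'$, and $\dim\E\cdot\dim\E'=D^2$. We put $\omega=\omega_\CC$.

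The space $K$ has two multiplications. The fusion product is $v\cdot w=\Lambda_\ell(v)w$, where $\ell$ is the longitude, and its unit is $[1]$. The second product is obtained from it by the mapping class operator $S$ that takes $\ell$ to the meridian $\mu$. Here $S\Lambda_\ell(v)S^{-1}=\Lambda_\mu(v)$, and the second unit is $S^{\pm1}[1]=D\omega$. The following proof shows that the support of one unit spans the principal block of the other multiplication. This is the counterpart of \cite[Lemma 5.1]{COV}.

\begin{pro}\label{pro:lagrangian}
There is a fusion subcategory $\E\subseteq\CC$ with $\E'=\E$ such that, for every handlebody $H$, the space $F(H)$ is spanned by the $\E$-coloured graphs in $H$. Equivalently, $F(H)$ is the common fixed space of the projections $\Lambda_{\alpha_i}(\omega_\E)$.
\end{pro}

\begin{proof}
Normalize the basis of $K$ so that $[1]$ is non-negative. Then $\omega$ is non-negative too, because it is so up to a phase and $\langle[1],\omega\rangle>0$. Write $[1]=\sum_be_b$, where $e_b$ is a positive multiple of $b$ and $b$ runs through the support. Let $F$ be the span of the $e_b$. The operator $\Lambda_\ell(e_b)$ is diagonal and maps $[1]$ to $e_b$. So the $e_b$ are orthogonal idempotents, and $F$ is a unital subalgebra of $K$. Exactly one of them, say $e_0$, satisfies $d(e_0)=1$, and $d$ vanishes on the others.

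For $v\in K$ we have $v\cdot\omega=d(v)\omega$ and $d(v)=D^2\langle\omega,v\rangle$. Taking $v=e_0$, we see that $\omega\in e_0\cdot K$ and that $\omega-\varepsilon e_0$ is non-negative for some $\varepsilon>0$. By Lemma~\ref{lem:diagonal},
\begin{equation}\label{eq:order}
\Lambda_\gamma(\omega)\geq\varepsilon\Lambda_\gamma(e_0)\geq0
\end{equation}
entrywise, for every curve $\gamma$. The operator $\Lambda_\ell(e_0)$ is a diagonal projection with range $e_0\cdot K$, while $\Lambda_\ell(\omega)$ has range $\mathbb C\omega$. So \eqref{eq:order} shows that $e_0\cdot K$ is exactly the span of the support of $\omega$. This span is $S^{-1}F$. Therefore $F$ is the range of $\Lambda_\mu(e_0)$.

It follows that $F$ is spanned by some of the vectors $[a]$. Since $F$ is a unital subalgebra, these are the simple objects of a fusion subcategory $\E$. We have $e_0=e_0\cdot\omega_\E=\omega_\E$. The range of $\Lambda_\mu(\omega_\E)$ is spanned by the simple objects of $\E'$, so $\E'=\E$.

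Now let $H$ have any genus. The operator $Q=\prod_i\Lambda_{\alpha_i}(\omega_\E)$ is a diagonal projection that fixes $Z(H)$. Its range is the sum of the summands of \eqref{eq:skein} with all $a_i\in\E$. The operator $\prod_i\Lambda_{\alpha_i}(\omega)$ has range $\mathbb CZ(H)$, and by \eqref{eq:order} it dominates $\varepsilon^gQ$ entrywise. Hence the range of $Q$ is $F(H)$.
\end{proof}

The category $\E$ is symmetric and has dimension $D$. By Deligne's theorem \cite{De}, there are a group $G$ of order $D$ and a central element $z$ with $z^2=1$ such that $\E$ is the subcategory of $\Rep(G)\boxtimes\sVec$ on which $z$ acts as the parity. Since dimensions are positive, the odd line has dimension $1$ and twist $-1$.

\begin{pro}\label{pro:count}
For every closed connected oriented $3$-manifold $M$,
\[
Z(M)=|\Hom(\pi_1M,G)|/|G|.
\]
\end{pro}

\begin{proof}
Choose a Heegaard splitting $M=H\cup_\Sigma(-H')$ of genus $g\geq3$. The phases by which mapping classes differ from permutations form a character of the mapping class group. This group is perfect \cite{Po}, so the character is trivial. Some mapping class takes $Z(H)$ to $Z(H')$. We may therefore assume that
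\[
Z(H)=\sum_bc_bb,\qquad Z(H')=\sum_bc_b'b,\qquad c_b,c_b'\geq0,
\]
and then $Z(M)=\sum_bc_bc_b'$.

An $\E$-coloured graph $\Gamma$ in $\Sigma\times(0,1)$ lies in a handlebody. By Lemma~\ref{lem:diagonal} and Proposition~\ref{pro:lagrangian}, its operator $\Lambda(\Gamma)$ is diagonal. The diagonal entries $\chi_b(\Gamma)$ are characters of the monoid of such graphs under stacking. The vectors $\Lambda(\Gamma)Z(H)$ span $F(H)$, so the characters $\chi_b$ with $c_b>0$ are distinct.

A homomorphism $\phi\colon\pi_1\Sigma\to G$ also gives a character $W_\phi$ of this monoid. Evaluate the $\Rep(G)$-part of $\Gamma$ by contracting its intertwiners with the holonomies of $\phi$. The $\sVec$-part reduces to a multiple of a framed link. To evaluate it, fix a spin structure on $M$ and take a factor $-1$ for each component whose induced spin structure does not bound; compare \cite{Ba}. These rules apply to graphs in any part of $M$ that carries a flat $G$-bundle. In a ball they agree with the evaluation in $\E$, so they respect the skein relations. By the Peter--Weyl theorem, $W_\phi$ determines $\phi$ up to conjugacy.

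We claim that
\[
\langle Z(H),\Lambda(\Gamma)Z(H)\rangle=\frac1{|G|}\sum_{\phi\in\Hom(\pi_1H,G)}W_\phi(\Gamma).
\]
Both sides respect the skein relations of $\E$ in $H$, so we may assume that $\Gamma$ lies in one summand of \eqref{eq:skein}. If some $a_i$ is non-trivial, both sides vanish, the right one by Schur orthogonality. For the empty graph the left side is $Z(\#^gS^1\times S^2)=D^{g-1}$, and so is the right side. This proves the claim, which can be written as
\[
\sum_bc_b^2\chi_b=\sum_{[\phi]}|C_G(\phi)|^{-1}W_\phi .
\]
Here $[\phi]$ runs through the conjugacy classes in $\Hom(\pi_1H,G)$, and $C_G(\phi)$ is the centralizer of the image of $\phi$.

Distinct characters of a monoid are linearly independent. So the relation $\chi_b=W_\phi$ is a bijection between the support of $Z(H)$ and these classes, and $c_b^2=|C_G(\phi)|^{-1}$. The same holds for $H'$. If $c_bc_b'>0$, then the corresponding $\phi$ factors through both $\pi_1H$ and $\pi_1H'$, hence through $\pi_1M$. Conversely, suppose that $\phi$ factors through $\pi_1M$, and take $b$ with $c_b>0$ and $\chi_b=W_\phi$. Then $W_\phi$ equals $1$ on each meridian of $H'$ coloured by $\omega_\E$. By Proposition~\ref{pro:lagrangian}, $b\in F(H')$, so $c_b'>0$. Thus $Z(M)$ is the sum of $|C_G(\phi)|^{-1}$ over the conjugacy classes in $\Hom(\pi_1M,G)$, as required.
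\end{proof}

\begin{cor}\label{cor:double}
The category $\CC$ is braided equivalent to $\ZZ(\Vect_{G_1})$ for some finite group $G_1$.
\end{cor}

\begin{proof}
By Proposition~\ref{pro:count} and Lemma~\ref{lem:weyl}, the theory $Z$ is unitarily isomorphic to the untwisted gauge theory of $G$ \cite{FQ}. That theory has a positive basis indexed by isomorphism classes of $G$-bundles. Transport this basis to $Z$ and apply Proposition~\ref{pro:lagrangian} again, obtaining a subcategory $\E_1=\E_1'$. The support of a solid torus now consists of bundles with trivial holonomy along the meridian, and the Dehn twist about the meridian fixes each of them. Hence all twists in $\E_1$ are trivial, and $\E_1\cong\Rep(G_1)$ for a finite group $G_1$.

A modular category containing $\Rep(G_1)$ as a subcategory equal to its own centralizer is braided equivalent to $\ZZ(\Vect_{G_1}^\tau)$ for some $\tau\in H^3(G_1,U(1))$ \cite[Section 4.4]{DGNO}. So $Z$ is the twisted Dijkgraaf--Witten invariant
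\[
Z(M)=\frac1{|G_1|}\sum_{\phi\in\Hom(\pi_1M,G_1)}\langle\tau,\phi_*[M]\rangle .
\]
By Proposition~\ref{pro:count} for the new basis, every summand equals $1$. Every class in $H_3(G_1,\mathbb Z)$ has the form $\phi_*[M]$, and $H^3(G_1,U(1))=\Hom(H_3(G_1,\mathbb Z),U(1))$. Hence $\tau$ is trivial.
\end{proof}

\section{A complete description of the sign-free models}\label{sec:main}

We now combine the previous sections.

\begin{proof}[Proof of Theorem~\ref{main}]
Partial traces preserve non-negativity, so (1) implies (2).

Assume (2). Passing to smaller hexagons, we obtain for every large $L$ a hexagon of side $3L$ such that the reduced density matrix of $U\Psi$ on the concentric hexagon of side $2L$ is non-negative. This matrix depends only on the gates inside the larger hexagon and on the reduced density matrix of $\Psi$ there. So we may delete all other gates and, by (F1), replace the surface by a sphere. Theorem~\ref{thm:basis} and Corollary~\ref{cor:double} now give (3).

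Assume (3). Then $\A$ is Morita equivalent to $\Vect_G$ \cite{ENO}. The equivalence can be taken unitary: module categories over $\Vect_G$ are given by $U(1)$-valued cocycles, and the unitary structure of a fusion category is unique \cite{Re}. The ground spaces of unitarily Morita equivalent Levin--Wen models on the regular lattice are related by a circuit of constant depth, with ancillas of constant dimension \cite{LVSV}. Finally, the sum of all admissible labellings is a non-negative ground state for $\Vect_G$.
\end{proof}

The theorem has the following consequence for Hamiltonians.

\begin{cor}\label{cor:stoq}
Suppose that $\ZZ(\A)$ is not equivalent to $\ZZ(\Vect_G)$ for any finite group $G$. Then for all $k,q$ there is $L_0$ with the following property. On a surface containing a hexagon of side $L_0$, no stoquastic Hamiltonian has its ground space inside the image of the Levin--Wen ground space under a circuit of depth $k$ on sites of dimension $q$.
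\end{cor}

\begin{proof}
By the Perron--Frobenius theorem, a stoquastic Hamiltonian has a non-negative ground state. Apply Theorem~\ref{main}.
\end{proof}

Here the Hamiltonian need not be commuting, frustration-free, gapped or even local. In particular, Hastings's conjecture on discrete gauge theories holds for all Hamiltonians whose ground spaces are related to those of a Levin--Wen model by such circuits.

\section{Concluding remarks and examples}\label{sec:remarks}

We begin with the model that motivated the problem.

\begin{exa}
The double semion model corresponds to $\A=\Vect_{\mathbb Z/2}^\tau$ with $\tau$ non-trivial. Here $D=2$, so the only possible group is $\mathbb Z/2$. The twists of $\ZZ(\Vect_{\mathbb Z/2})$ are $\pm1$, while $\ZZ(\A)$ has an object with twist $\sqrt{-1}$. So the ground state has an intrinsic sign problem, on the sphere and on every other closed oriented surface. This is Freedman's conjecture.
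\end{exa}

\begin{exa}
All objects of $\ZZ(\Vect_G)$ have integer dimension. Hence every Levin--Wen model with an anyon of non-integer dimension has an intrinsic sign problem. This covers the four cases left undecided in \cite{SYKC}: the doubled Fibonacci order, the doubled Ising order and its twisted version, and the centre of $\mathrm{PSU}(2)_5$.
\end{exa}

Signs in the $6j$-symbols of $\A$ can nevertheless be removable.

\begin{exa}
There is a non-trivial class $\tau$ on $(\mathbb Z/2)^3$ whose twisted double is equivalent to the untwisted double of the dihedral group of order $8$ \cite{GMN}. The corresponding model has no intrinsic sign problem. Further examples come from matched pairs of groups $(A,G)$, which by \cite{COV} describe the finite bijective solutions to the Pentagon Equation. The representation category of the bicrossed product Hopf algebra of $(A,G)$ has centre $\ZZ(\Vect_{G\bowtie A})$ \cite{BGM}. So these models satisfy the conditions of Theorem~\ref{main}, with the matched product as gauge group.
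\end{exa}

We close with the limits of the result. The proof gives no explicit value for $L_0$ in Corollary~\ref{cor:stoq}, and it needs the depth and the site dimension to be bounded. By contrast, Hastings's theorem on commuting Hamiltonians allows circuits whose range is a small fraction of $L$. We do not treat approximate circuits or quasi-local evolutions. Finally, an intrinsic sign problem in the present sense does not exclude every Monte Carlo method: twisted doubles can be simulated using non-stoquastic Hamiltonians \cite{Sh}.

\end{document}
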